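\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\def\M{{\mathcal{M}}}
\def\oM{{\overline{\mathcal{M}}}}
\def\A{{\mathcal{A}}}
\def\D{{\mathcal{D}}}
\def\J{{\mathcal{J}}}
\def\Q{{\mathbb Q}}
\def\d{{\partial}}
\def\e{{\varepsilon}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ev}{ev}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\title[A Lax equation for double ramification cycles]{A genus zero formula and a Lax equation for the cycle $\lambda_gDR_g(1,-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the generating series of the cycles $\lambda_gDR_g(1,-1)$ is a genus zero two-point function at a shifted point, and that its derivative satisfies a Lax equation with respect to restriction to the boundary. This attaches a spectral curve to the tautological ring. Residues on this curve produce, uniformly in the genus, large families of tautological classes that vanish on the boundary of $\oM_g$. Their intersections with $\kappa$-classes are polynomials in Faber's intersection numbers.
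\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Notations}
We write $\M_{g,n}\subset\oM_{g,n}$ for the moduli spaces of smooth and of stable complex curves. Their tautological rings in Chow and in cohomology are $R^*$ and $RH^*$, with rational coefficients. The $\kappa$-classes are those of Arbarello and Cornalba, so they are additive under the gluing maps. The double ramification cycle $DR_g(a_1,\dots,a_n)$ has codimension $g$ in $\oM_{g,n}$.

A class in $RH^*(\oM_g)$ is \emph{minimal} if its pull-back under every gluing map is zero. By Deligne's theorem~\cite[Section~8.2]{Del}, a cohomology class that vanishes on $\M_g$ is a sum of push-forwards under the gluing maps. Hence integration against a minimal class of dimension $d$ is a linear functional on $RH^d(\M_g)$, and so on $R^d(\M_g)$.

\subsection{Faber's conjecture}
Two established parts of Faber's conjecture~\cite{Fab} are used below.

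\begin{enumerate}
\item \emph{(Socle)} $R^{g-2}(\M_g)\cong\Q$, see~\cite{Fab,Loo}.
\item \emph{(Top intersections)} Let $\pi\colon\oM_{g,n}\to\oM_g$ be the forgetful map, and let $k_i\geq0$ with $\sum k_i=g-2$. The class
\[
\frac{\prod_{i=1}^n(2k_i+1)!!}{(2g-3+n)!}\;\pi_*\prod_{i=1}^n\psi_i^{k_i+1}\in R^{g-2}(\M_g)
\]
is independent of $n$ and of the $k_i$. Buryak and Shadrin~\cite{BurSha} proved this with double ramification cycles, and their paper describes the earlier proofs.
\end{enumerate}

Buryak and Shadrin suggested that the same cycles might bear on the remaining part, the perfect pairing. That part asserts that multiples of the minimal class $\lambda_g\lambda_{g-1}$ detect all of $R^*(\M_g)$. Pixton~\cite{Pix} has disproved it for $g=25$, using a further minimal class found by computer.

The expected answer is now that the Faber--Zagier relations are all the relations~\cite[Conjecture~2]{PanPix}. Hain and Looijenga~\cite{HaiLoo} conjectured that minimal classes detect the whole tautological ring. Both conjectures call for a systematic supply of minimal classes.

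\subsection{A genus zero formula}
Put
\[
D_g:=24^g\lambda_gDR_g(1,-1)\in R^{2g}(\oM_{g,2}),\qquad g\geq1,
\]
and let $\theta_g\in R^{2g-1}(\oM_{g,1})$ be its push-forward under the map forgetting the second point. Both cycles have dimension $g-1$.

\begin{theorem}\label{thm:star}
In $R^{2g}(\oM_{g,2})$ we have
\[
D_g=\sum_{m\geq1}\frac1{m!}\sum_{\substack{g_1+\cdots+g_m=g\\ g_i\geq1}}\xi_*\left([\oM_{0,m+2}]\times\theta_{g_1}\times\cdots\times\theta_{g_m}\right),
\]
where $\xi$ attaches the $m$ one-pointed curves to the last $m$ points of the rational curve.
\end{theorem}

Thus the derivative of the series $\sum\e^gD_g$ is an operator of quantum multiplication. Our second result, theorem~\ref{thm:lax}, says that restriction to the boundary acts on this operator as a commutator. Its spectrum is therefore a source of minimal classes.

\subsection{Minimal classes}
Let $t_1,t_2,\dots$ be variables and write $\exp(-\sum t_kx^k)=\sum_{k\geq0}\tau_kx^k$. Define
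\begin{equation}\label{eq:fk}
f_k(t):=\frac{6^{k+1}}{4k+6}\,[x^k]\Big(\sum_{j\geq0}\frac{\tau_jx^j}{(2j+1)!!}\Big)^{-2k-2}.
\end{equation}
Up to a constant, this is the generating polynomial of Faber's intersection numbers in genus $k+2$. We have $f_0(t)=1$. For $k\geq 1$, $f_k(t)$ is a non-zero multiple of $t_k$ plus a polynomial in $t_1,\dots,t_{k-1}$.

We say that $F\in\Q[f_0^{\pm1},f_1,f_2,\dots]$ has \emph{type} $(g,d)$ if each of its monomials $\prod f_k^{n_k}$ satisfies $\sum n_k=g-1-d$ and $\sum kn_k=d$. These polynomials form a space whose dimension is the partition number $p(d)$.

Consider two functions of $u$,
\begin{equation}\label{eq:fold}
\e=u^2-s^2,\qquad f=u+b_0s^2+\sum_{k\geq2}b_ku^k.
\end{equation}
Expand $f=\sum f_k^\pm\e^k$ near $u=\pm s$, so that $f^\pm_k\in\Q[b_0,b_2,b_3,\dots]((s))$. We call $F$ \emph{admissible} if $F(f^+)+F(f^-)$ contains no negative powers of $s$.

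\begin{theorem}\label{thm:minimal}
Let $0\leq d\leq g-2$. For every admissible $F$ of type $(g,d)$ there is a minimal class $Q_F\in RH^{3g-3-d}(\oM_g)$ such that
\[
\int_{\oM_g}Q_F\cdot\exp\Big(\sum_{k\geq1}t_k\kappa_k\Big)=F\big(f_0(t),f_1(t),\dots\big).
\]
\end{theorem}

The choice $F=f_{g-2}$ gives the socle functional. For an example in lower degree, take $F=f_1^2+2f_0f_2$, of type $(5,2)$. It evaluates to $\frac{15552}{175}t_1^2+\frac{432}{35}t_2$, in agreement with the relation $\kappa_1^2=\frac{72}5\kappa_2$ in $R^2(\M_5)$.

Let $N(\ell)$ be the coefficient of $q^\ell$ in $(1-q)^{-1}(1-q^2)^{-1}\prod_{k\geq1}(1-q^k)^{-1}$.

\begin{corollary}\label{cor:rank}
For $0\leq d\leq g-2$, the pairing between $R^d(\M_g)$ and the minimal classes has rank at least $p(d)-N(3d-g-1)$. As $g\to\infty$, this rank is $(1-o(1))\,p(d)$, uniformly for $d\leq g/2-\sqrt g\log g$.
\end{corollary}

\subsection{What is not proved}
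These results fall short of both conjectures above. Admissibility imposes more conditions than the Faber--Zagier relations are expected to, and corollary~\ref{cor:rank} gives nothing above the middle degree. We also do not decide which of the functionals $Q_F$ come from multiples of $\lambda_g\lambda_{g-1}$.

\subsection{Related work}
A different formula for $\lambda_gDR_g(1,-1)$, as a sum over chains decorated by $\psi$-classes, was proposed in~\cite{BurHerSha}. Star-shaped graphs like those in theorem~\ref{thm:star} occur in Nesterov's wall-crossing between Gromov--Witten and Hurwitz theory~\cite{Nes}, which may give another proof. Necklaces of the cycles $D_g$ were related to $\lambda_g\lambda_{g-1}$ by Blot, Shadrin, and Singh~\cite{BloShaSin}, building on work of Oberdieck and Pixton. In our language, those necklaces are the traces of powers of the Lax operator.

The operator $\delta$ below is an infinitesimal Givental transformation, see~\cite{FabShaZvo}. Cancellation of poles when two idempotents collide is the mechanism behind the relations of~\cite{PanPixZvo}. We use such a cancellation to construct functionals instead.

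\subsection{Organization of the paper}
Section~2 contains the geometry: the genus zero formula, the Lax equation, and a vector field on the spectral curve. Section~3 is elementary and concerns residues of differential polynomials in one variable. In section~4 we substitute the former into the latter.

\section{A Lax equation for DR-cycles}

\subsection{Tensor notation}
We regard a tautological class on $\oM_{g,n}$ as a tensor with $n$ legs. Contraction of two legs means push-forward under the gluing map. Insertion of the \emph{unit} $\one$ into a leg means push-forward under the forgetful map.

The unstable types $(0,2)$ and $(0,1)$ are spanned by the identity matrix and by $\one$. The class $[\oM_{0,3}]$ with $\one$ inserted is the identity. Tensors without legs are set to zero in genus $0$ and $1$. With these conventions every connected network of tensors has a value, independent of the order of the operations.

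Tensors with one and two legs are called vectors and matrices. We write $(a,b)$ for the contraction of two vectors and $\tr$ for the contraction of the two legs of a matrix. A letter such as $b$ may also denote a free leg. An identity with a free leg is an identity of classes with one more marked point.

Let $\d_b$ be the pull-back under the map forgetting a new point $b$. It satisfies the Leibniz rule with respect to contractions, and $\d_b\one=0$.

Set
\[
M:=\sum_{g\geq1}\e^gD_g,\qquad \theta:=M\one,\qquad C^k(b):=\sum_{g\geq0}(24\e)^g\lambda_gDR_g(1,-1,0)\,\psi_3^k.
\]
Here $b$ is the third leg, and the first two legs are the matrix indices. These matrices are symmetric. We write $C=C^0$, and a prime denotes $d/d\e$. The cycle $DR_g(1,-1,0)$ is the pull-back of $DR_g(1,-1)$. Together with the dilaton equation this gives
\begin{equation}\label{eq:dilaton}
C(b)=L^0_b+\d_bM,\qquad C^1(\one)=2\e M',
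\end{equation}
where $L^0_b$ is the class $[\oM_{0,3}]$.

\subsection{Two properties of DR-cycles}
The first property is~\cite[Theorem~5]{BurShaSpiZvo} for the multiplicities $(1,-1,0,\dots,0)$. Fix a point $l$ of multiplicity $0$. Then
\begin{equation}\label{eq:BSSZ}
\psi_1DR_g(1,-1,0,\dots,0)=\sum\xi_*\big(DR_{g_1}(1,-1,0_I)\times DR_{g_2}(1,-1,0_J)\big).
\end{equation}
The sum is over the stable splittings with $g_1+g_2=g$ in which the point $1$ lies on the first component, while the points $2$ and $l$ lie on the second.

The second property is the splitting rule, see~\cite{BurShaSpiZvo,Bur}. The pull-back of $\lambda_gDR_g$ to the non-separating boundary divisor is zero. Its pull-back to a separating divisor is $\lambda_{g_1}DR_{g_1}\times\lambda_{g_2}DR_{g_2}$, where the multiplicities at the node make the sum on each side zero. Since $DR_h(0,\dots,0)=(-1)^h\lambda_h$ and $\lambda_h^2=0$, this pull-back vanishes if a side of positive genus carries only zero multiplicities.

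\begin{lemma}\label{lem:commute}
For $k\geq0$ we have
\[
\psi_1C^k(b)=MC^k(b),\qquad\psi_2C^k(b)=C^k(b)M,\qquad[C(a),C^k(b)]=0.
\]
In particular, $[M',C(b)]=0$.
\end{lemma}

\begin{proof}
The first identity is~\eqref{eq:BSSZ} with three points, multiplied by $\lambda_g\psi_3^k$. The second is its transpose.

Let $C(a,b)$ be the analogous series with two points of multiplicity zero. Equation~\eqref{eq:BSSZ} with $l=a$ reads
\[
\psi_1C(a,b)=MC(a,b)+C(b)C(a).
\]
With $l=b$, the last term is $C(a)C(b)$ instead. Subtract the two equations and multiply by $\psi_b^k$ to get the third identity. The last statement then follows from~\eqref{eq:dilaton}.
\end{proof}

\subsection{Proof of the genus zero formula}
Define
\[
\widetilde M:=\sum_{m\geq1}\frac1{m!}[\oM_{0,m+2}](\cdot,\cdot,\theta,\dots,\theta),\qquad
L_b:=\sum_{m\geq0}\frac1{m!}[\oM_{0,m+3}](\cdot,\cdot,b,\theta,\dots,\theta).
\]
By the WDVV relation the matrices $L_b$ commute with each other. Also $L_\one$ is the identity and $L_b\one=b$.

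\begin{proof}[Proof of theorem~\ref{thm:star}]
We must show that $M=\widetilde M$. The Leibniz rule gives
\[
\widetilde M'=L_{\theta'},\qquad L^0_b+\d_b\widetilde M=L_{b+\d_b\theta}.
\]
So $\widetilde M$ satisfies $[\widetilde M',L_b^0+\d_b\widetilde M]=0$. By lemma~\ref{lem:commute}, $M$ satisfies the same equation. Moreover $\widetilde M\one=\theta=M\one$, since forgetting a point of $[\oM_{0,m+2}]$ gives zero for $m\geq2$.

Suppose that $M-\widetilde M=\e^gZ+O(\e^{g+1})$ with $g\geq1$. Comparing the coefficients of $\e^{g-1}$ in the two equations gives $[Z,L^0_b]=0$. Hence
\[
Zb=ZL_b^0\one=L^0_bZ\one=0.
\]
Every step holds in the Chow ring.
\end{proof}

From now on we work in cohomology. Let $\A$ be the space of power series in $\e$ whose coefficients are vectors. It is a commutative associative algebra with product $ab:=L_ab$ and unit $\one$. Put
\[
f:=\theta',\qquad \ell(a):=(a,\one).
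\]
Then $M'=L_f$ and $\ell(ab)=(a,b)$.

The map $b\mapsto b+\d_b\theta$ is the identity modulo $\e$, so it is invertible. Hence every $L_a$ has the form $C(b)$. A matrix $Z$ that commutes with $L_b$, for a free leg $b$, equals $L_{Z\one}$. By lemma~\ref{lem:commute}, each $C^k(b)$ is therefore a multiplication operator.

\subsection{Restriction to the boundary}
Introduce a formal symmetric matrix $r$ with $r\one=0$, and consider connected networks that contain $r$ exactly once. The value of such a network is computed by cutting it at $r$. It is a class on one moduli space or on a product of two, taken up to exchanging the two ends of $r$. We call these values $r$-tensors. Series of $r$-vectors form an $\A$-module.

For a class $\alpha$ on $\oM_{g,n}$ put
\[
\delta\alpha:=\sum_{i=1}^nr_i\,\psi_i\alpha-\sum_{\Gamma}\frac1{|\mathrm{Aut}\,\Gamma|}\,r_\Gamma\,\xi_\Gamma^*\alpha .
\]
Here $r_i$ attaches $r$ to the $i$-th leg. The second sum is over stable graphs with one edge, and $r_\Gamma$ joins the two halves of that edge through $r$. We let $\delta$ annihilate the identity matrix and $\one$. A class $\alpha$ on $\oM_g$ is minimal if and only if $\delta\alpha=0$.

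\begin{lemma}
The operator $\delta$ satisfies the Leibniz rule with respect to contractions and commutes with insertion of $\one$.
\end{lemma}

\begin{proof}
Pull back a glued class to a boundary divisor. The transversal terms are the boundary terms of the factors. The self-intersection term is $-\psi-\psi'$ at the glued node. With the sign in the definition of $\delta$, it equals the sum of the two leg terms of the factors.

Now let $\pi$ forget the point $n+1$. The boundary divisors of $\oM_{g,n+1}$ are the components of the preimages of boundary divisors of $\oM_{g,n}$, together with the sections $\Delta_i$. The former give the boundary terms of $\delta\pi_*\alpha$. The term of $\Delta_i$ combines with the $i$-th leg term, by $\pi^*\psi_i=\psi_i-\Delta_i$. The leg term at $n+1$ vanishes because $r\one=0$.
\end{proof}

\begin{theorem}\label{thm:lax}
Let $X:=rM-Mr$. Then
\[
\delta C^k(b)=[X,C^k(b)]+C^{k+1}(rb),\qquad\delta M'=[X,M'].
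\]
\end{theorem}

\begin{proof}
Consider a separating divisor with the points $1$ and $2$ on the same side. The other side has at most two special points, so it has positive genus, and all its multiplicities are zero. Such a divisor does not contribute. The remaining separating divisors contribute $-MrC^k-C^krM$.

By lemma~\ref{lem:commute}, the leg terms are $rMC^k+C^kMr+C^{k+1}(rb)$. The total is the first formula. The second is the case $k=1$, $b=\one$, by~\eqref{eq:dilaton}.
\end{proof}

\begin{remark}
Integrate these identities against any cohomological field theory with unit, semisimple or not. Theorem~\ref{thm:star} says that $M'$ is quantum multiplication by the tangent vector of a formal curve $\theta(\e)$ in the Frobenius manifold. Theorem~\ref{thm:lax} says that the Givental transformation $\exp(rz)$ preserves the spectrum of $M'$.
\end{remark}

Every $L_a$ is some $C(b)$, and $C^1(rb)$ is a multiplication operator. So theorem~\ref{thm:lax} gives
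\begin{equation}\label{eq:star}
\delta L_a=[X,L_a]+L_{a^*}
\end{equation}
for a unique $r$-vector $a^*$. This also holds when $a$ has free legs. The map $a\mapsto a^*$ is a $\Q[[\e]]$-linear derivation, and $f^*=0$.

\subsection{A vector field}
Define $\D\colon\A\to\A$ by
\[
(\D a,b):=\tr\big(L_b\,(L_a)'\big),
\]
where $b$ is a free leg. This is the classical map from differentials to the dualizing sheaf of a Gorenstein curve. The same formula applies to $r$-vectors and to Laurent series in $\e$. Put
\[
\Res a:=[\e^{-1}]\,\ell(a),\qquad\rho:=2r\theta .
\]
Note that $\rho$ is divisible by $\e$.

\begin{proposition}\label{prop:D}
The operator $\D$ is a derivation, $\Res\D a=0$, and $f-\D\e$ is divisible by $\e$. Moreover,
\[
\delta\ell(a)=\ell(a^*-\rho a),\qquad(\D a)^*=\D(a^*)+\rho\,\D a.
\]
\end{proposition}

\begin{proof}
The Leibniz rule follows from $L_{ac}=L_aL_c$, commutativity, and the cyclicity of the trace. Taking $b=\one$ gives $\ell(\D a)=(\tr L_a)'$, which has no residue.

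At $\e=0$, the vector $\D\e$ is the push-forward of $[\oM_{0,3}]$ to $\oM_{1,1}$, and $f$ is $\theta_1$. Both are zero-cycles of degree $1$, since $\int\lambda_1DR_1(1,-1)=1/24$.

The matrix $X$ is antisymmetric and $X\one=r\theta$. Applying~\eqref{eq:star} to $\ell(a)=(\one,L_a\one)$, we get
\[
\delta\ell(a)=\ell(a^*)-2(r\theta,a)=\ell(a^*-\rho a).
\]

Finally, apply $\delta$ to $\ell(b\,\D a)=\tr(L_b(L_a)')$. The left hand side becomes
\[
\ell\big(b^*\D a+b(\D a)^*-\rho\,b\,\D a\big).
\]
The right hand side becomes
\[
\ell\big(b^*\D a+b\,\D(a^*)\big)+\tr\big(L_b[X',L_a]\big).
\]
The last trace vanishes because $L_a$ and $L_b$ commute. Since $b$ is a free leg, the second formula follows.
\end{proof}

\section{Residues of differential polynomials}

\subsection{The residue map}
Let $\J:=\Q[\e_0,\e_1,\dots;\phi_0,\phi_1,\dots]$, with the derivation $\d\e_k=\e_{k+1}$, $\d\phi_k=\phi_{k+1}$. Let $\J_0$ be the subring generated by all the variables except $\e_0$. Put
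\[
\mathsf f:=\e_1+\e_0\phi_0 .
\]
The ring $\J[\e_0^{-1}]$ is freely generated over $\Q[\e_0^{\pm1}]$ by $\e_k$, $k\geq1$, and $\d^k\mathsf f$, $k\geq0$.

We view $\e_k$ and $\phi_k$ as the derivatives of two functions $\e(w)$ and $\phi(w)$. Let $\res P$ be the residue of $P\,dw$ at a simple zero of $\e$, written in terms of the derivatives at that zero. This defines a map
\[
\res\colon\J[(\e_0\e_1\e_2)^{-1}]\to\J_0[(\e_1\e_2)^{-1}].
\]
When $\e_1$ is invertible, integration by parts reduces any pole in $\e_0$ to a simple one. Also $\res(h/\e_0)=h/\e_1$ if $h$ does not involve $\e_0$. Therefore:
\begin{equation}\label{eq:kernel}
\text{if $\res P=0$, then $P-\d q$ has no pole in $\e_0$ for some $q$.}
\end{equation}
If $h$ involves neither $\e_0$ nor $\e_1$, Taylor expansion gives
\begin{equation}\label{eq:leading}
\res\frac h{\e_0^{k+1}}=\binom{-k-1}{k}\frac{h\,\e_2^k}{2^k\e_1^{2k+1}}+O(\e_1^{-2k}).
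\end{equation}

Near a simple zero of $\e$ we can expand $\mathsf f=\sum f_k\e^k$. Then $f_0=\e_1$ and $f_k\in\J_0[\e_1^{-1}]$. In this way any $F\in\Q[f_0^{\pm1},f_1,\dots]$ becomes an element of $\J_0[\e_1^{-1}]$.

Give $\e_k$ the bidegree $(2k-1,k-1)$ and $\phi_k$ the bidegree $(2k+2,k+1)$. Then $\d$ has bidegree $(2,1)$, the map $\res$ has bidegree $(-2,-1)$, and $f_k$ has bidegree $(k+1,k)$. A polynomial of type $(g,d)$ has bidegree $(g-1,d)$.

\subsection{Admissible polynomials are residues}

\begin{proposition}\label{prop:residue}
If $F$ is admissible of type $(g,d)$, then $F=\res P$ for some $P\in\J[\e_0^{-1}]$ of bidegree $(g+1,d+1)$.
\end{proposition}

We first allow a pole in $\e_2$, and then remove it.

\begin{lemma}\label{lem:local}
If $F$ is admissible, then $F=\res P$ for some $P\in\J[(\e_0\e_2)^{-1}]$.
\end{lemma}

\begin{proof}
Take complex polynomials $a(w)$ and $\phi(w)$ with $a(0)=a'(0)=0$ and $a''(0)\neq0$, and put $\e=a-s^2$. Call $H\in\J_0[(\e_1\e_2)^{-1}]$ \emph{bounded} if, for all such $a$ and $\phi$, the sum of its values at the two zeros of $\e$ near $0$ stays bounded as $s\to0$.

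If $P\in\J[(\e_0\e_2)^{-1}]$, then $\res P$ is bounded, because the sum is an integral over a fixed small circle.

An admissible $F$ is bounded too. In the coordinate $u=\sqrt a$, the function $\mathsf f=a'+\e\phi$ has constant term $-s^2\phi(0)$, and its coefficient of $u$ is non-zero at $s=0$. After division by this coefficient it has the form~\eqref{eq:fold}, with the $b_k$ holomorphic in $s^2$. Since $F$ is homogeneous, the division does not affect boundedness.

The ratio of the values of $\e_1$ at the two zeros tends to $-1$. So the pole in $\e_1$ of a bounded element cannot have positive even order. If the order is odd and at least $3$, we lower it by subtracting a residue of the form~\eqref{eq:leading}, and the difference is again bounded. We end with an element $H$ with at most a simple pole, and then $H=\res(H\e_1/\e_0)$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:residue}]
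Take $P$ from lemma~\ref{lem:local} and put $P_1:=F\e_1/\e_0$. Then $\res P=\res P_1$. The element $P$ has no pole in $\e_1$, and $P_1$ has no pole in $\e_2$. By~\eqref{eq:kernel}, there is $q\in\J[(\e_0\e_1\e_2)^{-1}]$ such that $P-P_1-\d q$ has no pole in $\e_0$.

Let $W$ be the quotient of $\J[(\e_0\e_1\e_2)^{-1}]$ by the span of the monomials in which at least one of $\e_0,\e_1,\e_2$ has a non-negative exponent. The derivation $\d$ acts on $W$, and $\d q=0$ in $W$.

The only term of $\d$ that raises the order of the pole in $\e_2$ is $\e_3\,\d/\d\e_2$, and this term is injective on $W$. Hence $\d$ is injective on $W$. It follows that $q=q_0+q_1+q_2$, where $q_i$ has no pole in $\e_i$.

Now $P-\d q_1$ and $P_1+\d q_2$ have the same polar part in $\e_0$. The first has no pole in $\e_1$ and the second has none in $\e_2$. So this polar part lies in $\J[\e_0^{-1}]$, and its residue is $F$. We take its component of bidegree $(g+1,d+1)$.
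\end{proof}

\subsection{Change of the coordinate}
Let $\varrho$ be a new differential variable. Define a derivation $P\mapsto P^*$ on $\J[\e_0^{-1}]$, with values linear in $\varrho,\d\varrho,\dots$, by
\begin{equation}\label{eq:rules}
\e_0^*=\mathsf f^*=0,\qquad(\d P)^*=\d(P^*)+\varrho\,\d P.
\end{equation}
Integration by parts gives an element $E_P\in\J[\e_0^{-1}]$ such that
\begin{equation}\label{eq:EP}
P^*-\varrho P\equiv\varrho\,E_P\quad\text{modulo the image of }\d.
\end{equation}

\begin{lemma}\label{lem:energy}
Let $P\in\J[\e_0^{-1}]$ and suppose that $\res P\in\Q[f_0^{\pm1},f_1,\dots]$. Then $\e_0E_P\in\J$.
\end{lemma}

\begin{proof}
Take power series $\e(w)$, with a simple zero at $0$, and $\phi(w)$. Let $\varrho(w)$ be any power series divisible by $\e$. Keep the functions $\e$ and $\mathsf f$ fixed, and pass to a coordinate $\tilde w$ with $d/d\tilde w=(1+\eta\varrho)\,d/dw$, where $\eta^2=0$.

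The difference $\mathsf f-d\e/d\tilde w$ is still divisible by $\e$, and the coefficients $f_k$ do not change. So the residue of $P$ does not change. By~\eqref{eq:rules} and~\eqref{eq:EP}, its variation is the residue of $\varrho E_P\,dw$.

This vanishes for all $\varrho$ divisible by $\e$, so $\e E_P$ is regular at $w=0$. The series $\e$ and $\phi$ were arbitrary. Hence $E_P$ has at most a simple pole in $\e_0$.
\end{proof}

\section{Construction of minimal classes}

We prove theorem~\ref{thm:minimal} in three steps. We define the class and show that it is minimal. We then compute its intersections with $\kappa$-classes in terms of those of the cycles $D_g$. Finally, we identify the latter with Faber's intersection numbers.

\subsection{The class $Q_F$}
By proposition~\ref{prop:D}, the series $\phi:=(f-\D\e)/\e$ belongs to $\A$. The assignment
\[
\e_k\mapsto\D^k\e,\qquad\phi_k\mapsto\D^k\phi
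\]
defines a homomorphism of differential rings $\iota\colon\J[\e_0^{-1}]\to\A[\e^{-1}]$. It sends $\J$ into $\A$ and $\mathsf f$ to $f$.

Grade classes by genus and dimension, and give $\e$ the bidegree $(-1,-1)$. Then $\theta$ has bidegree $(0,-1)$, the product of $\A$ has bidegree $(0,0)$, and $\D$ has bidegree $(2,1)$. So $\iota$ preserves bidegrees.

Let $P$ be as in proposition~\ref{prop:residue} and put
\[
Q_F:=\Res\iota(P).
\]
This is a tautological class of genus $g$ and dimension $d$.

\begin{proposition}\label{prop:minimal}
The class $Q_F$ is minimal.
\end{proposition}

\begin{proof}
In $\A$ we have $\e^*=f^*=0$. With proposition~\ref{prop:D}, this shows that the derivation $a\mapsto a^*$ obeys the rules~\eqref{eq:rules}, with $\varrho=\rho$. Since $\Res$ annihilates the image of $\D$, equation~\eqref{eq:EP} gives
\[
\delta Q_F=\Res\big(\iota(P)^*-\rho\,\iota(P)\big)=\Res\big(\rho\,\iota(E_P)\big).
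\]
The series $\rho$ is divisible by $\e$, and $\e\,\iota(E_P)\in\A$ by lemma~\ref{lem:energy}. Hence the residue is zero.
\end{proof}

\subsection{Intersections with $\kappa$-classes}
Put $\ev\alpha:=\int\alpha\cdot\exp(\sum t_k\kappa_k)$, and let $\ev$ of the identity matrix be $1$. Additivity of the $\kappa$-classes makes $\ev$ multiplicative under contractions. It does not respect insertion of $\one$, so we first remove the unit from the definition of $Q_F$.

The two components of the bidegree of $P$ differ by $g-d\geq2$. A monomial of $P$ with fewer than two of the factors $\e_k$ ($k\geq1$) and $\d^k\mathsf f$ is therefore either $\e_0^m\e_k$ with $k\geq2$, or $\e_0^m\d^k\mathsf f$ with $k\geq1$. Integration by parts replaces it by a multiple of a monomial with two factors. This changes neither $\res P$ nor $Q_F$. So we may assume that $\ell(\iota(P))$ is a sum of terms $\e^m(a,b)$, where $a$ and $b$ are series of classes of positive genus.

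Let $c=1+O(\e)$ be the value of $\ev$ on the three-legged tensor $L$, and put $\chi(a):=\ev L_a$. The map $\chi$ is a ring homomorphism. For $a$ and $b$ of positive genus we have $\chi(a)=c\ev a$, and so
\[
\ev(a,b)=c^{-2}\chi(ab).
\]
For any $a$, the definition of $\D$ gives $\ev\D a=c\,\chi(a)'$. Thus
\[
\chi(\D a)=c^2\chi(a)'.
\]
Introduce the coordinate $w$ by $dw=c^{-2}d\e$. Then $\chi$ takes $\D$ to $d/dw$, and $\ev Q_F$ is the residue of $P\,dw$ for the functions $\e(w)$ and $\chi(f)=\ev M'$. Therefore
\begin{equation}\label{eq:value}
\ev Q_F=F(f_0,f_1,\dots),\qquad\text{where }f_k=(k+1)\ev D_{k+1}.
\end{equation}

\subsection{Faber's intersection numbers}

\begin{lemma}\label{lem:faber}
For $h\geq1$ we have $h\ev D_h=f_{h-1}(t)$.
\end{lemma}

\begin{proof}
For $h=1$ both sides equal $1$. Let $h\geq2$. By theorem~\ref{thm:lax}, $\delta\tr M'=0$. So $\tr D_h$ is a minimal class on $\oM_{h+1}$, and it defines a functional on $R^{h-1}(\M_{h+1})$. By the formula for the top intersections there is a constant $c_h$ with
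\[
\int_{\oM_{h+1}}\tr D_h\cdot\pi_*\prod_{i=1}^n\psi_i^{k_i+1}=c_h\frac{(2h-1+n)!}{\prod_{i=1}^n(2k_i+1)!!},\qquad\sum k_i=h-1.
\]
For $n=1$ the left hand side is
\[
24^h\int_{\oM_{h,3}}\lambda_hDR_h(1,-1,0)\,\psi_3^h=\frac{24^h}{4^h(2h+1)!!},
\]
by~\cite[Proposition~3.1]{BloShaSin}. Hence $c_h=6^h/(2h+1)!$.

We now use the standard identity
\[
\exp\Big(\sum t_k\kappa_k\Big)=\sum_{n\geq0}\frac{(-1)^n}{n!}\sum_{k_1,\dots,k_n\geq1}\tau_{k_1}\cdots\tau_{k_n}\,\pi_*\prod_{i=1}^n\psi_i^{k_i+1}.
\]
Summing over $n$ with the binomial series, we obtain
\[
\ev D_h=\frac{6^h(2h-1)!}{(2h+1)!}\,[x^{h-1}]\Big(\sum_{j\geq0}\frac{\tau_jx^j}{(2j+1)!!}\Big)^{-2h}.
\]
After multiplication by $h$ this is~\eqref{eq:fk} with $k=h-1$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:minimal}]
Combine proposition~\ref{prop:minimal}, equation~\eqref{eq:value}, and lemma~\ref{lem:faber}.
\end{proof}

\subsection{Proof of corollary~\ref{cor:rank}}
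Put $\ell=3d-g-1$. In~\eqref{eq:fold}, give $u$ and $s$ degree $1$, $b_0$ degree $-1$, and $b_k$ degree $1-k$. Then $f_k^\pm$ is homogeneous of degree $1-2k$. For $F$ of type $(g,d)$, the sum $F(f^+)+F(f^-)$ is even in $s$ and has degree $-\ell-2$.

Its coefficient of $s^{-2i}$, $i\geq1$, is thus a combination of monomials in the $b_k$ of degree $-(\ell+2-2i)$. There are $N(\ell)$ such monomials in total. So the admissible polynomials form a space of dimension at least $p(d)-N(\ell)$. The polynomials $f_k(t)$, $k\geq1$, are algebraically independent, so distinct $F$ of type $(g,d)$ give distinct functionals. This proves the first statement.

Let $d\leq g/2-\sqrt g\log g$. If $\ell<0$, then $N(\ell)=0$. Otherwise $N(\ell)\leq(\ell+1)^2p(\ell)$ and
\[
\sqrt d-\sqrt\ell\geq\frac{d-\ell}{2\sqrt d}\geq\sqrt2\log g.
\]
The Hardy--Ramanujan asymptotic formula then gives $N(\ell)/p(d)=O\big(g^{3-2\pi/\sqrt3}\big)$, which tends to zero. \qed

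\end{document}
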